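# Global well-posedness in the energy class for two-dimensional density-dependent MHD and Navier–Stokes flows with vacuum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the density-dependent incompressible MHD equations on $\mathbb R^2$ have exactly one global finite-energy weak solution whenever the initial density is bounded, the mass is finite and positive, and the initial energy is finite. No derivative, spatial weight, compatibility condition or smallness is required of the data. The solution satisfies the energy equality and is regular for positive times. The same holds for bounded densities with uniformly positive local mass. Without magnetic field, this answers Lions' uniqueness question on the plane, with constant viscosity and with vacuum, for all densities covered by his existence theorem.

## 1. Introduction

Fix $\mu,\nu>0$ and consider on $\mathbb R^2$ the system

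$$
\begin{cases}
\partial_t\rho+\operatorname{div}(\rho u)=0,\\
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)-\mu\Delta u+\nabla P=\operatorname{div}(H\otimes H),\\
\partial_tH+u\cdot\nabla H-\nu\Delta H=H\cdot\nabla u,\\
\operatorname{div}u=\operatorname{div}H=0,
\end{cases}\tag{1.1}
$$

where $P$ includes the magnetic pressure. We assume that

$$
0\le\rho_0\in L^\infty,\qquad \sqrt{\rho_0}\,u_0\in L^2,\qquad H_0\in L^2,\qquad \operatorname{div}H_0=0,\tag{1.2}
$$

and that one of the following conditions holds:

- **(M)** $0<\int\rho_0\,dx<\infty$.
- **(T)** $\inf_{x\in\mathbb R^2}\int_{B(x,R)}\rho_0>0$ for some $R>0$.

We write $\|\cdot\|_p$ for the $L^p(\mathbb R^2)$ norm, $\|\cdot\|=\|\cdot\|_2$, and $L^p_tY=L^p(0,T;Y)$. Let $\mathcal D_\sigma$ be the space of smooth, compactly supported, divergence-free fields. Set

$$
\mathcal W=\{v\in H^1_{\rm loc}:\nabla v\in L^2\},\qquad \|v\|_{\mathcal W}=\|v\|_{L^2(B_1)}+\|\nabla v\|.
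$$

**Definition.** A *weak solution* on $[0,T]$ is a triple $(\rho,u,H)$ with

$$
0\le\rho\in L^\infty_{t,x},\quad u\in L^2_t\mathcal W,\quad \sqrt\rho\,u\in L^\infty_tL^2,\quad H\in L^\infty_tL^2\cap L^2_tH^1
$$

that satisfies (1.1), with initial values $(\rho_0,\rho_0u_0,H_0)$, against test functions in $C_c^\infty([0,T)\times\mathbb R^2)$. Test fields for the momentum equation are divergence free. No energy inequality is assumed.

### Previous results

**MHD.** Lü, Xu and Zhong [1] proved local existence and uniqueness of strong solutions when, in addition to (1.2),

$$
\bar x^a\rho_0\in L^1\cap H^1\cap W^{1,q},\qquad \bar x^{a/2}H_0\in L^2,\qquad \nabla u_0,\ \nabla H_0\in L^2.\tag{1.3}
$$

Here $a>1$, $q>2$ and $\bar x=(e+|x|^2)^{1/2}\log^{1+\eta_0}(e+|x|^2)$ with $\eta_0>0$. They showed in [2] that these solutions are global. Recently X. Wang [3], who also allows a nearly constant variable viscosity, obtained global strong solutions for $(1+|x|^2)\rho_0\in L^1$, $\rho_0\in H^1\cap W^{1,q}$, $\nabla u_0\in L^2$ and $H_0\in L^1\cap H^1$.

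**Navier–Stokes ($H=0$).** Lions [4] constructed global weak solutions and asked whether they are unique in two dimensions. For densities bounded away from zero, this was settled by Hao, Shao, Wei and Zhang [5] and by Škondrić [6]. With vacuum, after the work of Danchin and Mucha [7] and of Prange and Tan [8], the strongest uniqueness results on the plane that we know of are the following.

- Hao, Shao, Wei and Zhang [9] proved uniqueness of Lions' weak solutions when $u_0\in H^1$ and $\rho_0$ is compactly supported or satisfies (T).
- For $\rho_0=\mathbf 1_D$ with $D$ a bounded Lipschitz domain, Škondrić and Violini [10] treated critical velocities in $\dot B^0_{2,1}$.
- For the same patches and $u_0\in L^2$, Violini [11] proved uniqueness among solutions satisfying additional time-weighted higher-order bounds.

Uniqueness at the energy level for general densities with vacuum is described as open in the recent paper [12].

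### The result

Let $\Pi$ be the orthogonal projection in $L^2$ onto the closure of $\sqrt{\rho_0}\,\mathcal D_\sigma$. The weak formulation sees only $\Pi(\sqrt{\rho_0}u_0)$. This equals $\sqrt{\rho_0}u_0$ if $u_0$ is divergence free and belongs to $L^2$ or, by Lemma 2.2, to $\mathcal W$. Put

$$
\mathcal E_0=\tfrac12\|\Pi(\sqrt{\rho_0}u_0)\|^2+\tfrac12\|H_0\|^2 .
$$

A dot denotes the material derivative $D_t=\partial_t+u\cdot\nabla$. The precise meaning of $\sqrt\rho\,\dot u$ is given in Section 3.

**Theorem 1.** *Assume (1.2) and either (M) or (T). Then (1.1) has a global weak solution, and it is the only weak solution on any interval $[0,T]$. It has the following properties.*

*(i) The fields $\sqrt\rho\,u$ and $H$ belong to $C([0,\infty);L^2)$, with initial values $\Pi(\sqrt{\rho_0}u_0)$ and $H_0$. For all $t\ge0$,*

$$
\tfrac12\|\sqrt\rho\,u(t)\|^2+\tfrac12\|H(t)\|^2+\int_0^t\big(\mu\|\nabla u\|^2+\nu\|\nabla H\|^2\big)\,ds=\mathcal E_0 .
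$$

*(ii) The momentum and induction equations hold almost everywhere, and*

$$
\operatorname*{ess\,sup}_{t>0}\,t\|(\nabla u,\nabla H)\|^2+\int_0^\infty t\,\|(\sqrt\rho\,\dot u,\nabla^2u,\nabla P,\dot H,\nabla^2H)\|^2dt\le C(\mu,\nu,\|\rho_0\|_\infty,\mathcal E_0).
$$

*(iii) If also $u_0\in\mathcal W$, $\operatorname{div}u_0=0$ and $H_0\in H^1$, then (ii) holds without the factors $t$. The constant then depends also on $\|\nabla u_0\|$ and $\|\nabla H_0\|$.*

*(iv) The flow $X(t,\cdot)$ of $u$ is a measure-preserving homeomorphism, and $\nabla X-I\in L^\infty(0,T;L^p)$ for all $T<\infty$ and $2\le p<\infty$.*

*(v) For fixed $\rho_0$ and $T$, the map $(\sqrt{\rho_0}u_0,H_0)\mapsto(\sqrt\rho\,u,H,\nabla u,\nabla H)$ is continuous from $L^2(\mathbb R^2)$ to $L^2((0,T)\times\mathbb R^2)$.*

Thus every weight and every derivative in (1.3) is removed. Under (1.3), the strong solution of [1, 2] is the only solution of finite energy.

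The theorem is new also for $H_0=0$. It lowers the velocity regularity in the uniqueness theorem of [9] to the energy level and replaces compact support by finite mass. It removes from [11] both the patch structure and the restriction on the class of solutions. Moreover, each of Lions' three hypotheses on a nonzero density in $\mathbb R^2$ (recalled in [8, §1.1]) implies (M) or (T). Two of them force $|\{\rho_0<\delta\}|<\infty$ for some $\delta>0$, and the third gives $\rho_0\in L^1$ by Hölder's inequality.

We do not treat variable viscosity, or densities satisfying neither (M) nor (T).

### Method

We first show, by duality for the linearized system, that every weak solution satisfies (ii). This does not give a Lipschitz flow, but it gives a Sobolev flow. We then compare two solutions by testing the momentum equations with the *difference of their flows*. Since both flows preserve area, the divergence of this difference is a Jacobian determinant. Wente's inequality therefore controls each pressure separately, and no estimate for the difference of the pressures or densities is needed. One dual problem handles the kinetic terms, and Osgood's lemma concludes.

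Several ingredients are known. Lagrangian comparison in the presence of vacuum comes from [7], and backward dual problems were used in [8, 9]. Testing with the material derivative goes back to Hoff, and the compensated-compactness bound for the pressure to Desjardins; both are used in [2, 9]. The propagation of local mass in Lemma 2.2 follows [9].

## 2. Preliminaries

We use $(\nabla v)_{ij}=\partial_jv^i$, $\nabla^\perp=(-\partial_2,\partial_1)$, a standard mollifier $\eta_\delta$, and the Frobenius norm on matrices. On $2\times2$ matrices, the adjugate $\operatorname{adj}$ is a linear isometric involution.

We use the standard inequalities

$$
\|f\|_p\le C\sqrt p\,\|f\|^{2/p}\|\nabla f\|^{1-2/p},\qquad \|f\|_\infty^2\le C\|f\|\|\nabla^2f\|,\qquad \|f\|_4\le C\|f\|_{\dot H^{1/2}},\tag{2.1}
$$

where $2\le p<\infty$ and $C$ is independent of $p$. Wente's inequality (see [13]) states that $\|\nabla^\perp f\cdot\nabla g\|_{\dot H^{-1}}\le C\|\nabla f\|\|\nabla g\|$ for scalar $f,g\in\mathcal W$. For vector fields $v,w\in\mathcal W$ it gives

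$$
\|\operatorname{tr}(\nabla v\operatorname{adj}\nabla w)\|_{\dot H^{-1}}\le C\|\nabla v\|\|\nabla w\|,\tag{2.2}
$$

because this trace is a sum of two Jacobians. For $v=w$ the trace equals $2\det\nabla v$.

Let $A_k=\{2^k<|x|<2^{k+1}\}$, and let $v_{A_k}$ be the mean of $v\in\mathcal W$ over $A_k$. Poincaré's inequality gives $|v_{A_{k+1}}-v_{A_k}|\le C\|\nabla v\|_{L^2(A_k\cup A_{k+1})}$. By Cauchy–Schwarz, the numbers $c_k=|v_{A_k}|+\|\nabla v\|_{L^2(A_k)}$ satisfy

$$
c_k\le C\sqrt k\,\|v\|_{\mathcal W}\quad(k\ge1),\qquad c_k=o(\sqrt k).\tag{2.3}
$$

Chaining annuli centered at $x$ and at $0$ in the same way gives $|v*\eta_1(x)|\le C\sqrt{\log(2+|x|)}\,\|v\|_{\mathcal W}$. Also $\|v-v*\eta_1\|_{H^1}\le C\|\nabla v\|$. Hence

$$
\|vg\|_{L^2(B_R)}\le C\sqrt{\log R}\,\|v\|_{\mathcal W}\|g\|_{H^1}\qquad(R\ge2).\tag{2.4}
$$

### A solenoidal cutoff

Fix $\chi\in C_c^\infty(B_2;[0,1])$ equal to $1$ near $\overline{B_1}$, and put $\chi_k=\chi(2^{-k}\cdot)$. For divergence-free $v\in L^2_{\rm loc}$, let $\psi_k$ be the stream function of $v$ with zero mean on $A_k$. Define

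$$
\mathcal T_Nv=\frac1N\sum_{k=N+1}^{2N}\nabla^\perp(\chi_k\psi_k)=\theta_Nv+\mathcal R_Nv,
$$

where $\theta_N=N^{-1}\sum\chi_k$ and $\mathcal R_Nv=N^{-1}\sum\psi_k\nabla^\perp\chi_k$. The field $\mathcal T_Nv$ is divergence free and supported in $\Omega_N=B_{2^{2N+1}}$.

**Lemma 2.1.** *For $m=0,1,2$,*

$$
\|\mathcal R_Nv\|_{H^m}\le CN^{-1}\|v\|_{H^m(\Omega_N)},\qquad \|\mathcal R_Nv\|_\infty\le CN^{-1/2}\|v\|_{\mathcal W}.\tag{2.5}
$$

*For divergence-free $v\in\mathcal W$, we have $\|\mathcal T_Nv\|_{\mathcal W}\le C\|v\|_{\mathcal W}$ and $\mathcal T_Nv\to v$ in $\mathcal W$.*

*Proof.* The terms of $\mathcal R_Nv$ have disjoint supports. The Poincaré and Sobolev inequalities on annuli give

$$
\|\psi_k\|_{L^2(A_k)}\le C2^k\|v\|_{L^2(A_k)},\qquad \|v\|_{L^2(A_k)}+\|\psi_k\|_{L^\infty(A_k)}\le C2^kc_k .
$$

Together with (2.3), these imply (2.5). They also give

$$
\|\nabla\mathcal R_Nv\|^2+\|v\otimes\nabla\theta_N\|^2\le CN^{-2}\sum_{k=N+1}^{2N}c_k^2 .
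$$

By (2.3), the right side is at most $C\|v\|_{\mathcal W}^2$ and tends to zero. ∎

### Transport

Let $u\in L^2_t\mathcal W$ be divergence free. The decomposition preceding (2.4) shows that $u/(1+|x|)\in L^1_tL^1+L^1_tL^\infty$. The DiPerna–Lions theory [14] therefore provides the following facts.

- The field $u$ has a unique almost-everywhere flow $X$, which is measure preserving and almost everywhere invertible.
- At each time, the flows of $u*\eta_\delta$ converge to $X$ locally in measure.
- The unique bounded solution of the continuity equation is given by $\rho(t)\circ X(t)=\rho_0$. It belongs to $C_tL^p_{\rm loc}$ for every $p<\infty$.

If $f\in L^2_tH^1_{\rm loc}$ and $\partial_tf\in L^1_tL^1_{\rm loc}$, then

$$
f(t)\circ X(t)=f(0)+\int_0^t(D_tf)\circ X\,ds.\tag{2.6}
$$

To see this, mollify $f$ and pass to the limit on each set $\{y:\sup_t|X(t,y)|\le R\}$, using measure preservation.

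Let $\mathcal W_\rho=\{v\in\mathcal W:\sqrt\rho\,v\in L^2\}$, with norm $\|v\|_\rho=\|\sqrt\rho\,v\|+\|\nabla v\|$, and let $\mathcal V_\rho$ be its divergence-free subspace. We call $(\rho,u)$ *admissible* if $u$ is as above, $\rho\ge0$ is a bounded solution of the continuity equation, and for all $t\in[0,T]$

$$
\|v\|_{\mathcal W}\le C\|v\|_{\rho(t)}\ \text{ on }\mathcal W_{\rho(t)},\qquad \mathcal D_\sigma\text{ is dense in }\mathcal V_{\rho(t)},\tag{2.7}
$$

with $C$ independent of $t$. Admissibility is preserved by restriction to subintervals and by the time reversal $(\rho,u)(t)\mapsto(\rho,-u)(T-t)$. The pair $(1,u)$ is always admissible.

**Lemma 2.2.** *Let $\rho$ be transported by $u$, with $\|\sqrt\rho\,u\|\le K$ a.e. in time. If $\rho_0$ satisfies (M) or (T), then every $\rho(t)$ satisfies the same condition, and $(\rho,u)$ is admissible. In case (T), also $\|v\|_{H^1}\le C\|v\|_{\rho(t)}$.*

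*Proof.* The total mass is conserved. For compactly supported Lipschitz $\varphi$,

$$
\Big|\frac d{dt}\|\sqrt\rho\,\varphi\|^2\Big|\le2K\|\nabla\varphi\|_\infty\|\sqrt\rho\,\varphi\|.
$$

Hence $\int_{B(x,R)}\rho_0\ge c^2$ implies $\int_{B'}\rho(t)\ge c^2/4$, where $B'=B(x,R+2KT/c)$. Poincaré's inequality then gives

$$
\|v\|_{L^2(B')}^2\le C\big(\|\sqrt{\rho(t)}\,v\|^2_{L^2(B')}+\|\nabla v\|^2_{L^2(B')}\big),\tag{2.8}
$$

with $C=C(c,R,K,T,\|\rho_0\|_\infty)$. Taking one large ball proves the inequality in (2.7). In case (T), integrating (2.8) over $x$ gives the $H^1$ bound.

For $v\in\mathcal V_{\rho(t)}$, (2.5) shows that $\|\sqrt{\rho(t)}\,\mathcal R_Nv\|\to0$. Here we use the $L^\infty$ bound in case (M) and the $L^2$ bound in case (T). Thus $\mathcal T_Nv\to v$ in $\mathcal V_{\rho(t)}$, and mollification completes the proof. ∎

The next lemma allows test fields that are not solenoidal.

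**Lemma 2.3.** *Let $0\le\rho\in L^\infty$, with $\mathcal D_\sigma$ dense in $\mathcal V_\rho$. Suppose that $\sqrt\rho\,a=\operatorname{div}S-\nabla q$ with $a,S,\nabla q\in L^2$. Then for every $w\in\mathcal W_\rho$ with $\operatorname{div}w\in\dot H^{-1}$,*

$$
\Big|\int\big(\sqrt\rho\,a\cdot w+S:\nabla w\big)\Big|\le\|\nabla q\|\,\|\operatorname{div}w\|_{\dot H^{-1}} .
$$

*Proof.* The field $\zeta=\nabla\Delta^{-1}\operatorname{div}w$ satisfies $\|\zeta\|=\|\operatorname{div}w\|_{\dot H^{-1}}$ and $\|\nabla\zeta\|=\|\operatorname{div}w\|$. By density, the integral vanishes on $w-\zeta\in\mathcal V_\rho$. On $\zeta\in H^1$ it equals $-\int\nabla q\cdot\zeta$. ∎

## 3. Linear equations with a finite-energy drift

Throughout this section $u\in L^2_t\mathcal W$ is divergence free. The constants in (3.3), (3.4) and (3.7) depend only on $\mu$, $\nu$, and upper bounds for $\|\rho\|_\infty$ and $\|\nabla u\|_{L^2_{t,x}}$. By Lemma 2.1 and mollification, we may fix divergence-free $b^n\in C_c^\infty([0,T]\times\mathbb R^2)$ with $b^n\to u$ in $L^2_t\mathcal W$.

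**Lemma 3.1.** *For divergence-free $h_0\in L^2$, the problem*

$$
D_th-\nu\Delta h=h\cdot\nabla u,\qquad \operatorname{div}h=0,\qquad h(0)=h_0\tag{3.1}
$$

*has a unique solution in $L^\infty_tL^2\cap L^2_tH^1$. It belongs to $C_tL^2$ and satisfies*

$$
\tfrac12\|h(t)\|^2+\nu\int_0^t\|\nabla h\|^2=\tfrac12\|h_0\|^2+\int_0^t\!\!\int h\otimes h:\nabla u,\tag{3.2}
$$

$$
\sup_t\|h\|^2+\int_0^T\|\nabla h\|^2\le C\|h_0\|^2 .\tag{3.3}
$$

*If $h_0\in H^{1/2}$, then also*

$$
\sup_t\|h\|_{\dot H^{1/2}}^2+\int_0^T\|h\|^2_{\dot H^{3/2}}\le C\|h_0\|^2_{\dot H^{1/2}} .\tag{3.4}
$$

*Proof.* A solution lies in $L^4_{t,x}$, so $h\cdot\nabla u\in L^{4/3}_{t,x}$. Its mollification satisfies $D_th_\delta-\nu\Delta h_\delta=(h\cdot\nabla u)_\delta+r_\delta$, where

$$
r_\delta(x)=\int\big[(u(x)-u(y))\cdot\nabla\eta_\delta(x-y)\big]\,(h(y)-h(x))\,dy .
$$

Since $\|r_\delta\|_{4/3}\le C\|\nabla u\|\sup_{|z|\le\delta}\|h(\cdot+z)-h\|_4$, we have $r_\delta\to0$ in $L^{4/3}_{t,x}$.

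Multiply the equation by $\chi(x/R)h_\delta$ and let $R\to\infty$. The transport term is $O(R^{-1}\sqrt{\log R})$ by (2.4), so we obtain an energy identity for $h_\delta$. The same identity for $h_\delta-h_{\delta'}$ shows that $h_\delta$ is Cauchy in $C_tL^2$, and (3.2) follows in the limit. Gronwall's lemma and $\|h\|_4^2\le C\|h\|\|\nabla h\|$ give (3.3), hence uniqueness.

For existence, first let $h_0\in H^{1/2}$. Let $h=h^n$ be the smooth solution with drift $b=b^n$ and datum $h_0*\eta_{1/n}$. Put

$$
m=\|h\|_{\dot H^{1/2}},\qquad \ell=\|h\|_{\dot H^{3/2}},\qquad \Lambda=(-\Delta)^{1/2},\qquad \delta_zf=f(\cdot+z)-f .
$$

By (2.1), $|\int(h\cdot\nabla b)\cdot\Lambda h|\le C\|\nabla b\|m\ell$. Integrating by parts in the double-integral form of the $\dot H^{1/2}$ inner product gives

$$
\Big|\int(b\cdot\nabla h)\cdot\Lambda h\Big|\le C\iint\frac{|\delta_zb||\delta_zh|^2}{|z|^4}\,dx\,dz\le C\|\nabla b\|\int\frac{\|\delta_zh\|\|\delta_z\nabla h\|}{|z|^3}\,dz\le C\|\nabla b\|m\ell .
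$$

Thus $(m^2)'+\nu\ell^2\le C\|\nabla b\|^2m^2$, which proves (3.4) for $h^n$. By the Aubin–Lions lemma, $h^n$ converges in $L^2_tL^2_{\rm loc}$ to the solution of (3.1). General $h_0\in L^2$ is reached by linearity and (3.3). ∎

Now let $(\rho,u)$ be admissible, let $h$ solve (3.1), and let $f\in L^2_{t,x}$. Consider

$$
\rho\dot v-\mu\Delta v+\nabla q=\sqrt\rho\,f+\operatorname{div}(h\otimes h),\qquad\operatorname{div}v=0.\tag{3.5}
$$

A *weak solution* with datum $v_0$, where $\sqrt{\rho_0}v_0\in L^2$, is a divergence-free $v\in L^2_t\mathcal W$ with $\sqrt\rho\,v\in L^\infty_tL^2$ such that

$$
\iint\big[\rho v\cdot D_t\phi-(\mu\nabla v+h\otimes h):\nabla\phi+\sqrt\rho\,f\cdot\phi\big]=-\int\rho_0v_0\cdot\phi(0)\tag{3.6}
$$

for all divergence-free $\phi\in C_c^\infty([0,T)\times\mathbb R^2)$.

If $\sqrt{\rho_0}\,v\circ X\in H^1_tL^2$, we define $\sqrt\rho\,\dot v$ by

$$
(\sqrt\rho\,\dot v)\circ X=\partial_t(\sqrt{\rho_0}\,v\circ X),
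$$

and we set $\rho\dot v=\sqrt\rho\,(\sqrt\rho\,\dot v)$. Differentiating $\int\rho_0(v\cdot\phi)\circ X$ shows that $\rho\dot v=\partial_t(\rho v)+\operatorname{div}(\rho v\otimes u)$.

**Proposition 3.2.** *(a) If $v_0\in\mathcal V_{\rho_0}$ and $h_0\in H^{1/2}$, there is a weak solution such that $\sqrt{\rho_0}\,v\circ X$ belongs to $H^1_tL^2$ and has initial value $\sqrt{\rho_0}v_0$. It satisfies (3.5) almost everywhere, and*

$$
\|\nabla v\|_{L^\infty_tL^2}^2+\int_0^T\|(\sqrt\rho\,\dot v,\nabla^2v,\nabla q)\|^2\le C\Big(\|\nabla v_0\|^2+\|h_0\|_{\dot H^{1/2}}^4+\int_0^T\|f\|^2\Big).\tag{3.7}
$$

*(b) For any datum there is at most one weak solution.*

*Proof.* **Step 1: smooth drift and positive density.** Let $v_0\in\mathcal D_\sigma$, $0<\varepsilon\le1$, $r=\rho+\varepsilon$ and $b=b^n$. Put $\Sigma=h^n\otimes h^n$, with $h^n$ as in the preceding proof. In this step a dot means $\partial_t+b\cdot\nabla$. The problem

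$$
r\dot v-\mu\Delta v+\nabla q=\sqrt\rho\,f+\operatorname{div}\Sigma,\qquad\operatorname{div}v=0,\qquad v(0)=v_0
$$

has a solution in $H^1_tL^2\cap L^2_tH^2$. Indeed, use Galerkin's method with the test function $\partial_tv$, which requires no regularity of $r$, and then apply the Leray projection to the equation.

Multiplying the equation by $\dot v$ gives

$$
\begin{aligned}
\|\sqrt r\,\dot v\|^2+\frac d{dt}\Big(\frac\mu2\|\nabla v\|^2+\int\Sigma:\nabla v\Big)
={}&\int\sqrt\rho\,f\cdot\dot v-\int\nabla q\cdot(b\cdot\nabla v)\\
&-\int(\mu\nabla v+\Sigma):(\nabla v\nabla b)+\int\dot\Sigma:\nabla v .
\end{aligned}
$$

Since $\operatorname{div}(b\cdot\nabla v)=-\operatorname{tr}(\nabla v\operatorname{adj}\nabla b)$, inequality (2.2) bounds the pressure term by $C\|\nabla q\|\|\nabla b\|\|\nabla v\|$. The cubic viscous term is at most $C\|\nabla b\|\|\nabla v\|\|\nabla^2v\|$.

In the terms containing $\Sigma$, substitute $\dot h^n=\nu\Delta h^n+h^n\cdot\nabla b$ and integrate the Laplacian by parts. With $m,\ell$ as above, we have $\||h^n|^2\|_4^2\le Cm^3\ell$. These terms are therefore bounded by

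$$
\begin{aligned}
&C\int\big(|h^n||\nabla h^n||\nabla^2v|+|\nabla h^n|^2|\nabla v|+|h^n|^2|\nabla b||\nabla v|\big)\\
&\qquad\le C\Big(m\ell\|\nabla^2v\|+\ell^2\|\nabla v\|+\|\nabla b\|\big(m^3\ell+\|\nabla v\|\|\nabla^2v\|\big)\Big).
\end{aligned}
$$

Orthogonality of $\Delta v$ and $\nabla q$ gives $\|(\nabla^2v,\nabla q)\|\le C(\|\sqrt r\,\dot v\|+\|f\|+m\ell)$.

Let $M=\|h_0\|_{\dot H^{1/2}}$, so that $m\le CM$ and $\int_0^T\ell^2\le CM^2$. For large $C_1$, the quantity

$$
\mathcal F=\frac\mu2\|\nabla v\|^2+\int\Sigma:\nabla v+C_1M^4
$$

is comparable to $\|\nabla v\|^2+M^4$. Young's inequality yields

$$
\mathcal F'+c\|(\sqrt r\,\dot v,\nabla^2v,\nabla q)\|^2\le C\big(\|\nabla b\|^2\mathcal F+\|f\|^2+\ell^2\mathcal F^{1/2}\big).
$$

Apply Gronwall's lemma and absorb the resulting term $CM^2\sup_t\mathcal F^{1/2}$. This proves (3.7), with $\sqrt r$ in place of $\sqrt\rho$, uniformly in $\varepsilon$ and large $n$.

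**Step 2: $n\to\infty$.** For fixed $\varepsilon$, the material derivatives are bounded in $L^2_{t,x}$, and $\|v(t)\|\le\|v_0\|+\int_0^t\|\dot v\|$. Since $b^n\to u$ strongly in $L^2_tL^2_{\rm loc}$, a weak limit gives

$$
v^\varepsilon\in L^\infty_tH^1\cap L^2_tH^2,\qquad D_tv^\varepsilon\in L^2_{t,x},\qquad v^\varepsilon(0)=v_0 .\tag{3.8}
$$

This field solves (3.5) with $(\rho+\varepsilon)D_tv^\varepsilon$ in place of $\rho\dot v$, and it obeys the bounds of Step 1. By (2.4), $\partial_tv^\varepsilon\in L^1_tL^2_{\rm loc}$.

**Step 3: $\varepsilon\to0$.** For general $v_0\in\mathcal V_{\rho_0}$, use data $v_0^\varepsilon\in\mathcal D_\sigma$ converging to $v_0$ in $\mathcal V_{\rho_0}$. By (2.6), $\sqrt{\rho_0}\,v^\varepsilon\circ X$ is bounded in $H^1_tL^2$. By (2.7), $v^\varepsilon$ is then bounded in $L^\infty_t\mathcal W$. Moreover, $\varepsilon D_tv^\varepsilon=O(\sqrt\varepsilon)$ in $L^2_{t,x}$. Along a subsequence,

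$$
v^\varepsilon\rightharpoonup v\ \text{ in }L^2_t\mathcal W,\qquad \sqrt\rho\,D_tv^\varepsilon\rightharpoonup\sqrt\rho\,\dot v\ \text{ in }L^2_{t,x},\tag{3.9}
$$

and $v$ has all the properties in (a).

**Step 4: uniqueness.** Let $w$ be the difference of two weak solutions. Apply Steps 1–3 backward in time, with zero terminal data, to

$$
\rho\dot v+\mu\Delta v-\nabla q=\rho w .\tag{3.10}
$$

The field $\mathcal T_Nv^\varepsilon$ has compact spatial support, vanishes at time $T$, and belongs to $W^{1,1}_tL^2\cap L^2_tH^2$. By (2.4) and mollification, it is a valid test field for $w$. We have

$$
D_t\mathcal T_Nv^\varepsilon-\theta_ND_tv^\varepsilon=(u\cdot\nabla\theta_N)v^\varepsilon+\mathcal R_N(\partial_tv^\varepsilon)+u\cdot\nabla\mathcal R_Nv^\varepsilon .
$$

By (2.4), (2.5) and $\partial_tv^\varepsilon=D_tv^\varepsilon-u\cdot\nabla v^\varepsilon$, the $L^2$ norm of this expression is at most

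$$
CN^{-1}\|D_tv^\varepsilon\|+CN^{-1/2}\|u\|_{\mathcal W}\|v^\varepsilon\|_{H^2}.
$$

By (3.8), this tends to zero in $L^1(0,T)$. Letting first $N\to\infty$ and then $\varepsilon\to0$, using (3.9), we obtain

$$
\iint\big(\rho\dot v\cdot w-\mu\nabla v:\nabla w\big)=0 .
$$

On the other hand, Lemma 2.3 lets us test (3.10) with $w(t)\in\mathcal V_{\rho(t)}$ for a.e. $t$. The same integral therefore equals $\iint\rho|w|^2$, so $\sqrt\rho\,w=0$.

The equation for $w$ now reads $\int\nabla w:\nabla\phi=0$ for a.e. $t$ and all $\phi\in\mathcal D_\sigma$. By (2.7), $w=0$. ∎

## 4. Every weak solution is regular

Let $(\rho,u,H)$ be any weak solution on $[0,T]$ with data as in Theorem 1. We prove (i)–(iv) on this interval. By Lemma 2.2, $(\rho,u)$ is admissible. The field $u$ is a weak solution of (3.5) with $f=0$ and $h=H$.

**Proof of (i).** Choose $\phi_k\in\mathcal D_\sigma$ with $\sqrt{\rho_0}\phi_k\to\Pi(\sqrt{\rho_0}u_0)$. Let $h_k$ solve (3.1) with datum $H_0*\eta_{1/k}$. By (3.3), $h_k\to H$ in $L^4_{t,x}$. Let $v_k$ be given by Proposition 3.2(a), with datum $\phi_k$, $h=h_k$ and $f=0$. Lemma 2.3 gives

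$$
\frac d{dt}\|\sqrt\rho\,(v_k-v_l)\|^2+\mu\|\nabla(v_k-v_l)\|^2\le C\|h_k\otimes h_k-h_l\otimes h_l\|^2 .
$$

Thus $\sqrt{\rho_0}\,v_k\circ X$ converges in $C_tL^2$ and $v_k$ converges in $L^2_t\mathcal W$. The limit satisfies (3.6) with datum $u_0$, so it equals $u$ by Proposition 3.2(b). Consequently,

$$
\sqrt{\rho_0}\,u\circ X\in C([0,T];L^2),\quad\text{with initial value }\Pi(\sqrt{\rho_0}u_0).\tag{4.1}
$$

Composition with $X(t)$ is a strongly continuous family of unitary operators on $L^2$, so $\sqrt\rho\,u\in C_tL^2$ as well. Pass to the limit in the energy identity for $v_k$ and add (3.2). The coupling terms cancel, which proves (i).

In particular, a weak solution can be restarted at any time.

**Proof of (ii) and (iii).** For a.e. $s$ we have $u(s)\in\mathcal V_{\rho(s)}$ and $H(s)\in H^1$. Both parts of Proposition 3.2, applied on $[s,T]$, give

$$
\|\nabla u\|^2_{L^\infty(s,T;L^2)}+\int_s^T\|(\sqrt\rho\,\dot u,\nabla^2u,\nabla P)\|^2\le C\big(\|\nabla u(s)\|^2+\|H(s)\|^2\|\nabla H(s)\|^2\big).
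$$

Integration in $s$ proves the bounds on $u$ and $P$ in (ii). It follows that

$$
\int_0^Tt\|H\cdot\nabla u\|^2\le C\Big(\int_0^T\|H\|_4^4\Big)^{1/2}\Big(\int_0^Tt^2\|\nabla u\|^2\|\nabla^2u\|^2\Big)^{1/2}\le C .
$$

Now apply Proposition 3.2 to $v=H$ on $[s,T]$, with density $1$, viscosity $\nu$, $h=0$ and $f=H\cdot\nabla u$. Integration in $s$ gives the bounds on $H$. All constants are independent of $T$. Taking $s=0$ in both applications proves (iii).

Property (iv) is contained in the next lemma.

**Lemma 4.1.** *Let $g\in L^2(0,T)$ satisfy $g\ge\|\nabla u\|+\sqrt t\,\|\nabla^2u\|$. Then $X(t)$ is a homeomorphism, and $X(t)^{\pm1}\in W^{1,p}_{\rm loc}$ for all $p<\infty$. The matrix $F=\nabla X$ satisfies*

$$
\det F=1,\qquad \partial_tF=(\nabla u\circ X)F,\qquad F-I\in L^\infty_tL^p\quad(2\le p<\infty).
$$

*If $\|g\|_{L^2(0,T)}$ is smaller than an absolute constant, then*

$$
\|F(t)-I\|_p\le t^{1/p}\qquad(2\le p\le8).\tag{4.2}
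$$

*Proof.* By (2.1),

$$
\|\nabla u(t)\|_q\le C\sqrt q\;t^{1/q-1/2}g(t)\qquad(2\le q<\infty).\tag{4.3}
$$

Put $\beta_q(t)=\int_0^t\|\nabla u\|_q\,ds$. Cauchy–Schwarz gives $\beta_q(t)\le Cq\,t^{1/q}\|g\|_{L^2(0,t)}$. Splitting the integral at an arbitrarily small time also shows that $\beta_q(T)=o(q)$ as $q\to\infty$.

Let $X_\delta$ be the flow of $u*\eta_\delta$, and set $L_\delta(t)=\int_0^t|\nabla u*\eta_\delta|\circ X_\delta\,ds$. Then $|\nabla X_\delta-I|\le e^{L_\delta}-1$. Measure preservation gives $\|L_\delta(t)\|_q\le\beta_q(t)$, so

$$
\|\nabla X_\delta(t)-I\|_p\le\sum_{k\ge1}\frac{\beta_{kp}(t)^k}{k!}\le\sum_{k\ge1}\Big(\frac{e\,\beta_{kp}(t)}k\Big)^k .
$$

This series converges for every $p\ge2$. It is also at most $t^{1/p}\sum_{k\ge1}(Cp\|g\|_{L^2(0,T)})^k$, which gives (4.2) for $X_\delta$ when $g$ is small.

Since $\det\nabla X_\delta=1$, we have $\|\nabla(X_\delta^{-1})-I\|_p=\|\nabla X_\delta-I\|_p$. By Morrey's inequality and convergence in measure, $X_\delta(t)$ and its inverse converge locally uniformly to mutually inverse maps. The bounds and the identity $\det F=1$ pass to the limit. The uniform Hölder bound also shows that $X(t,B_R)$ stays bounded for $t\le T$.

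Because $X(t)^{\pm1}$ preserve measure, smooth approximation proves the chain rule for $f\circ X(t)^{\pm1}$ whenever $f\in W^{1,r}_{\rm loc}$ with $r>1$. These compositions lie in $W^{1,s}_{\rm loc}$ for all $s<r$. Differentiating $X(t)=\mathrm{id}+\int_0^tu\circ X\,ds$ now gives the equation for $F$. ∎

## 5. Uniqueness

Let $(\rho_i,u_i,H_i)$, $i=1,2$, be weak solutions with the same data. Let $P_i$ be their pressures, $X_i$ their flows, and $F_i=\nabla X_i$. By Section 4 and (2.1),

$$
g(t)=\sum_{i=1}^2\Big[\|\nabla u_i\|+\sqrt t\,\big(\|\nabla^2u_i\|+\|\nabla P_i\|+\|H_i\|_\infty^2\big)\Big]
$$

belongs to $L^2(0,T)$. Decrease $T$ so that (4.2) holds for both flows. The constants below remain valid if $T$ is decreased further.

### Step 1. Comparing the flows

In Lagrangian variables, set

$$
Y=X_1-X_2,\qquad Z=\partial_tY=u_1\circ X_1-u_2\circ X_2,\qquad E=I-F_2F_1^{-1},
$$

$$
G_i=\nabla u_i\circ X_i,\qquad K_i=H_i\circ X_i,\qquad S_i=\mu G_i+K_i\otimes K_i .
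$$

By Section 4, $\sqrt{\rho_0}Z\in H^1(s,T;L^2)$ for every $s>0$. By (4.1),

$$
\sqrt{\rho_0}Z\in C([0,T];L^2),\qquad \sqrt{\rho_0}Z(0)=0.\tag{5.1}
$$

In particular, $\sqrt{\rho_0}Y\in C^1([0,T];L^2)$.

Since $E=(F_1-F_2)\operatorname{adj}F_1$, estimate (4.2) gives

$$
\|E(t)\|\le4t^{1/2},\qquad\|E(t)\|_4\le4t^{1/4}.\tag{5.2}
$$

The equations for $F_i$ give

$$
\partial_tE=G_1-G_2+G_2E-EG_1 .\tag{5.3}
$$

By (4.3) and (5.2), $\|\partial_tE\|\le Cg$. Hence $E\in H^1_tL^2$, with $E(0)=0$.

For a Lagrangian function $f$, write

$$
f^{(i)}=f\circ X_i^{-1},\qquad \nabla_if=\nabla f\,F_i^{-1}=(\nabla f^{(i)})\circ X_i .
$$

Since $\det(I-E)=1$, we have $\operatorname{tr}E=\det E$ and

$$
\nabla_1f=\nabla_2f\,(I-E),\quad \nabla_2f=\nabla_1f\,(I-\operatorname{adj}E),\quad \nabla_1Y=E,\quad\nabla_2Y=-\operatorname{adj}E.\tag{5.4}
$$

Thus $\operatorname{div}Y^{(1)}=\det\nabla Y^{(1)}$ and $\operatorname{div}Y^{(2)}=-\det\nabla Y^{(2)}$. By (2.2),

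$$
Y^{(i)}\in\mathcal W_{\rho_i(t)},\qquad\|\operatorname{div}Y^{(i)}\|_{\dot H^{-1}}\le C\|E\|^2.\tag{5.5}
$$

Next, let $\{i,j\}=\{1,2\}$, and suppose that $f^{(i)}$ is divergence free with $\nabla f^{(i)}\in H^1$. By (5.4), $\operatorname{tr}\nabla_jf=\pm\operatorname{tr}(\nabla_jf\operatorname{adj}\nabla_jY)$. By (2.1), (2.2) and (5.2),

$$
\|\nabla_jf\|\le C\big(\|\nabla f^{(i)}\|+\sqrt t\,\|\nabla^2f^{(i)}\|\big),\qquad\|\operatorname{div}f^{(j)}\|_{\dot H^{-1}}\le C\|\nabla_jf\|\,\|E\|.\tag{5.6}
$$

### Step 2. The quantity to be estimated

Define the nondecreasing functions

$$
\lambda(t)=\sup_{0<s\le t}\frac{\|E(s)\|^2}{16s}\le1,\qquad J(t)=\int_0^tg^2\,\omega(\lambda)\,ds,\qquad\kappa=J+\sqrt{\lambda J},
$$

where $\omega(s)=s(2-\log s)$ and $\omega(0)=0$.

For $p\ge2$, Hölder's inequality, interpolation, (4.3) and (5.2) give

$$
\int|G_i||E|^2\le\|G_i\|_p\|E\|^{2-4/p}\|E\|_4^{4/p}\le C\sqrt{pt}\;g\,\lambda^{1-2/p}.
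$$

When $\lambda(t)>0$, choose $p=2-\log\lambda(t)$. The right side is then at most $C\sqrt t\,g\sqrt{\lambda\,\omega(\lambda)}$. The same bound holds for $(\|\nabla P_i\|+\|H_i\|_\infty^2)\|E\|^2$, by the definition of $g$. Cauchy–Schwarz in time yields, for $0<\tau\le T$,

$$
\sum_{i=1}^2\int_0^\tau\Big[\int|G_i||E|^2+\big(\|\nabla P_i\|+\|H_i\|^2_\infty\big)\|E\|^2\Big]dt\le C\tau\kappa(\tau).\tag{5.7}
$$

### Step 3. The magnetic fields

Fix $\psi_0$ with $\nabla^\perp\psi_0=H_0$, and define

$$
\psi_i(t)=\psi_0+\int_0^t\big(\nu\operatorname{curl}H_i-u_i^1H_i^2+u_i^2H_i^1\big)\,ds .
$$

The induction equation shows that $\nabla^\perp\psi_i=H_i$. Hence $(\partial_t+u_i\cdot\nabla)\psi_i=\nu\Delta\psi_i$. By (2.6), the function $\alpha=\psi_1\circ X_1-\psi_2\circ X_2$ satisfies

$$
\alpha(0)=0,\qquad \partial_t\alpha=\nu\big(\Delta\psi_1\circ X_1-\Delta\psi_2\circ X_2\big)\in L^2_{t,x}.
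$$

Let $k_i=\nabla\psi_i\circ X_i$, viewed as row vectors, and put $d=\nabla_1\alpha=k_1-k_2+k_2E$. By (5.4), $\alpha^{(i)}\in H^1$ for a.e. $t$. Integrating each term by parts in its own Eulerian variables gives

$$
\frac12\frac d{dt}\|\alpha\|^2=-\nu\int\big(\nabla_1\alpha\cdot k_1-\nabla_2\alpha\cdot k_2\big)\le-\nu\|d\|^2+2\nu\|d\|\,\|H_2\|_\infty\|E\| .
$$

Since $|K_1-K_2|\le|d|+|K_2||E|$, estimate (5.7) implies

$$
\int_0^\tau\|K_1-K_2\|^2\,dt\le C\tau\kappa(\tau).\tag{5.8}
$$

Summing over the intervals $(2^{-k-1}\tau,2^{-k}\tau)$ also gives

$$
\int_0^\tau t^{-1/2}\|K_1-K_2\|^2\,dt\le C\sqrt\tau\,\kappa(\tau).\tag{5.9}
$$

### Step 4. Testing with the displacement

Test the $i$-th momentum equation with $Y^{(i)}$, using Lemma 2.3 and (5.5). Passing to Lagrangian variables and subtracting, we obtain

$$
\frac d{dt}\int\rho_0Z\cdot Y\le\|\sqrt{\rho_0}Z\|^2-\int S_1:\nabla_1Y+\int S_2:\nabla_2Y+C\sum_i\|\nabla P_i\|\,\|E\|^2 .
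$$

By (5.4), $\nabla_1Y=E$ and $|\nabla_2Y-E|\le|E|^2$. The two stress terms therefore sum to at most

$$
-\mu\int(G_1-G_2):E+\mu\int|G_2||E|^2+\|K_1-K_2\|^2+C\sum_i\|H_i\|_\infty^2\|E\|^2 .
$$

By (5.3),

$$
\frac12\frac d{dt}\|E\|^2\le\int(G_1-G_2):E+\int(|G_1|+|G_2|)|E|^2 .
$$

Fix $\tau\in(0,T]$ and put $z=\|\sqrt{\rho_0}Z\|_{L^2(0,\tau;L^2)}$. Combining these inequalities, integrating, and using (5.7) and (5.8), we get

$$
\frac\mu2\|E(\tau)\|^2+\int\rho_0Z(\tau)\cdot Y(\tau)\le z^2+C\tau\kappa(\tau).\tag{5.10}
$$

### Step 5. The dual problem

We now bound $\int\rho_0Z(\tau)\cdot Y(\tau)$ from below. As in Lemma 2.3, decompose $Y^{(1)}(\tau)=\phi+\zeta$. By (5.5),

$$
\phi\in\mathcal V_{\rho_1(\tau)},\qquad\|\nabla\phi\|\le C\|E(\tau)\|,\qquad\|\zeta\|\le C\|E(\tau)\|^2.\tag{5.11}
$$

Apply Proposition 3.2(a) backward on $[0,\tau]$, with drift $u_1$ and terminal datum $\phi$, to solve

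$$
\rho_1\dot v+\mu\Delta v-\nabla q=2\rho_1Z^{(1)},\qquad\operatorname{div}v=0.\tag{5.12}
$$

Put

$$
V=v\circ X_1,\qquad n(t)=\|\nabla v\|+\sqrt t\,\big(\|\nabla^2v\|+\|\nabla q\|\big),\qquad Q=z+\|E(\tau)\| .
$$

Estimate (3.7) gives

$$
\|\nabla v\|_{L^\infty(0,\tau;L^2)}\le CQ,\qquad\|n\|_{L^2(0,\tau)}\le C\sqrt\tau\,Q.\tag{5.13}
$$

Test the first momentum equation with $V^{(1)}=v$, the second with $V^{(2)}$, and (5.12) with $Z^{(1)}$. These tests are allowed by Lemma 2.3. Indeed, $\sqrt{\rho_0}V$ and $\sqrt{\rho_0}Z$ lie in $L^2$. Moreover, (5.6), applied to $f=V$ and to $f=u_2\circ X_2$, bounds the gradients and gives

$$
\|\operatorname{div}V^{(2)}\|_{\dot H^{-1}}\le Cn\|E\|,\qquad\|\operatorname{div}Z^{(1)}\|_{\dot H^{-1}}\le Cg\|E\| .
$$

We obtain

$$
\frac d{dt}\int\rho_0Z\cdot V=2\|\sqrt{\rho_0}Z\|^2+\int\big(-S_1:\nabla_1V+S_2:\nabla_2V+\mu\nabla_1V:\nabla_1Z\big)+\mathcal P,\tag{5.14}
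$$

where the pressure contribution satisfies

$$
|\mathcal P|\le C\big(\|\nabla P_2\|\,n+\|\nabla q\|\,g\big)\|E\|\le Cgn\sqrt\lambda .
$$

Since $\nabla_1Z=G_1-G_2+G_2E$, the leading viscous terms in (5.14) cancel. What remains of them is

$$
\mu\int\big[\nabla_1V:(G_2E)-G_2:(\nabla_1V\operatorname{adj}E)\big].
$$

Its absolute value is at most $C\|G_2\|_4\|\nabla v\|_4\|E\|\le Cgn\sqrt\lambda$.

The magnetic terms in (5.14) are bounded by

$$
\Big(\sum_i\|H_i\|_\infty\|K_1-K_2\|+\|H_2\|_\infty^2\|E\|\Big)\|\nabla v\|\le CQ\,t^{-1/4}g^{1/2}\|K_1-K_2\|+Cgn\sqrt\lambda .
$$

By (5.13), we have $\int_0^\tau gn\sqrt\lambda\,dt\le CQ\sqrt{\tau J(\tau)}$. By (5.9) and $\int_0^\tau g\,dt\le C\sqrt\tau$, we have

$$
\int_0^\tau t^{-1/4}g^{1/2}\|K_1-K_2\|\,dt\le C\sqrt{\tau\kappa(\tau)} .
$$

Integrate (5.14) over $(s,\tau)$ and let $s\to0$, using (5.1). Together with (5.11), this gives

$$
\int\rho_0Z(\tau)\cdot Y(\tau)\ge2z^2-CQ\sqrt{\tau\kappa(\tau)}-C\|\sqrt{\rho_0}Z(\tau)\|\,\|E(\tau)\|^2.\tag{5.15}
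$$

### Step 6. Conclusion

By (5.1), we can decrease $T$ so that $C\|\sqrt{\rho_0}Z(\tau)\|\le\mu/4$ in (5.15) for all $\tau\le T$. Then (5.10) and (5.15) give

$$
\frac\mu4\|E(\tau)\|^2+z^2\le C\tau\kappa(\tau)+C\big(z+\|E(\tau)\|\big)\sqrt{\tau\kappa(\tau)} .
$$

Hence $\|E(\tau)\|^2\le C\tau\kappa(\tau)$. Since $\kappa$ is nondecreasing, it follows that $\lambda\le C(J+\sqrt{\lambda J})$. Therefore

$$
\lambda(\tau)\le C\int_0^\tau g(t)^2\,\omega(\lambda(t))\,dt\qquad(0<\tau\le T).
$$

Here $g^2\in L^1(0,T)$, the function $\omega$ is increasing on $[0,1]$, and $\int_0^1ds/\omega(s)=\infty$. Osgood's lemma gives $\lambda\equiv0$.

Thus $E=0$ and $z=0$. The first identity says that $Y(t)$ is constant in space. The second says that $\sqrt{\rho_0}Y(t)=0$. Since $\rho_0\not\equiv0$, we conclude that $X_1=X_2$. Hence $\rho_1=\rho_2$ and $u_1=u_2$, and (5.8) gives $H_1=H_2$.

This proves uniqueness for a short time. By (i) and Lemma 2.2, the argument can be restarted at the endpoint of any interval on which the solutions agree. They therefore agree on their whole interval of definition. ∎

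## 6. Existence and continuous dependence

### Approximate solutions

Choose linearly independent $e_j\in\mathcal D_\sigma$ such that every element of $\mathcal D_\sigma$ is a $C^1$ limit of finite linear combinations supported in a fixed ball. Let $\mathcal X_n=\operatorname{span}(e_1,\dots,e_n)$. Choose $u_0^n\in\mathcal X_n$ and $\varepsilon_n\downarrow0$ such that

$$
\sqrt{\rho_0}u_0^n\to\Pi(\sqrt{\rho_0}u_0)\ \text{ in }L^2,\qquad\varepsilon_n\|u_0^n\|^2\to0 .
$$

For $b\in C_t\mathcal X_n$, let $\rho_b$ be the transport of $\rho_0+\varepsilon_n$ by $b$. Let $H_b$ solve (3.1) with drift $b$ and datum $H_0$. Define $v\in C^1_t\mathcal X_n$ by $v(0)=u_0^n$ and

$$
\int\rho_b(\partial_tv+b\cdot\nabla v)\cdot e_j+\int(\mu\nabla v+H_b\otimes H_b):\nabla e_j=0\qquad(j\le n).
$$

This is a linear ODE whose mass matrix is uniformly positive for fixed $n$. Its coefficients are Lipschitz in $b$ on bounded sets: for $\rho_b$, change variables along the flow, and for $H_b$, use the energy estimate. Thus $b\mapsto v$ is a contraction for short times.

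Its fixed point $(\rho^n,u^n,H^n)$ satisfies the energy identity, and hence extends globally. Fix $T$. Since $\rho^n(0)\ge\rho_0$, estimate (2.8) bounds $u^n$ in $L^2_t\mathcal W$ uniformly in $n$. In case (T), it also bounds $u^n$ in $L^2_tH^1$.

### Compactness

Along a subsequence, $u^n\rightharpoonup u$ in $L^2_t\mathcal W$. By the Aubin–Lions lemma, $H^n\to H$ in $L^2_tL^2_{\rm loc}$.

Both $\rho^n$ and $(\rho^n)^2$ solve the continuity equation with drift $u^n$. After a further extraction, they converge weakly in $L^2_{\rm loc}$, uniformly in time, and hence in $C_tH^{-1}_{\rm loc}$. Their limits solve the continuity equation with drift $u$ and data $\rho_0$ and $\rho_0^2$. By uniqueness for that equation, the limits are $\rho$ and $\rho^2$. Expanding $|\rho^n-\rho|^2$ shows that

$$
\rho^n\to\rho\quad\text{in }C_tL^p_{\rm loc}\quad(p<\infty).\tag{6.1}
$$

In particular, $\sqrt{\rho^n}u^n\rightharpoonup\sqrt\rho\,u$ weakly-$*$ in $L^\infty_tL^2$.

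Put $w^n=u^n-u$ and $m^n=\rho^nu^n-\rho u$. For each $j$, the functions $\int\rho^nu^n\cdot e_j$, $n\ge j$, are bounded in $H^1(0,T)$. Hence $\int m^n\cdot e_j\to0$ in $L^\infty(0,T)$.

The sequence $m^n$ is bounded in $L^\infty_tL^2$. For fixed $N$, the operator $\mathcal T_N$ maps bounded sets of divergence-free fields in $\mathcal W$ to precompact sets of divergence-free fields in $L^2$. It follows that $\iint m^n\cdot\mathcal T_Nw^n\to0$. Since $m^n=\rho w^n+(\rho^n-\rho)u^n$, (6.1) gives

$$
\iint\rho\,w^n\cdot\mathcal T_Nw^n\to0 .
$$

By (6.1) and the energy bound, $\limsup_n\|\sqrt\rho\,w^n\|_{L^2((0,T)\times\Omega_N)}\le C$, with $C$ independent of $N$. By (2.5), $\|\sqrt\rho\,\mathcal R_Nw^n\|_{L^2_{t,x}}\le CN^{-1/2}$ in both cases (M) and (T). Therefore

$$
\limsup_{n\to\infty}\iint\theta_N\,\rho\,|w^n|^2\le CN^{-1/2}.
$$

Letting $N\to\infty$ shows that $\sqrt\rho\,w^n\to0$ in $L^2_tL^2_{\rm loc}$. With (6.1), this gives $\rho^nu^n\otimes u^n\to\rho u\otimes u$ in $L^1_tL^1_{\rm loc}$.

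We can now pass to the limit in every equation and obtain a weak solution on $[0,T]$. By Section 5, the solutions for different $T$ agree, so they define a global solution. It satisfies (i)–(iv) by Section 4.

### Proof of (v)

Consider solutions with the same $\rho_0$ whose data $(\sqrt{\rho_0}u_0,H_0)$ converge in $L^2$. The compactness argument above applies to them. By uniqueness, the whole sequence $(\sqrt\rho\,u,H,\nabla u,\nabla H)$ converges weakly in $L^2_{t,x}$ to the corresponding quantities for the limiting data.

Integrating the energy equality over $(0,2T)$ gives, for each of these solutions,

$$
\int_0^{2T}\Big[\tfrac12\|\sqrt\rho\,u\|^2+\tfrac12\|H\|^2+(2T-t)\big(\mu\|\nabla u\|^2+\nu\|\nabla H\|^2\big)\Big]dt=2T\mathcal E_0 .
$$

The left side is a squared Hilbert norm, and the right side converges. Weak convergence and convergence of norms imply strong convergence on $(0,T)$. This completes the proof of Theorem 1. ∎
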